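\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\g}{\mathbf g}
\newcommand{\Defn}[1]{{\boldmath\it\bfseries #1}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Extensions of hyperboloidal data]{Asymptotically flat extensions of hyperboloidal initial data sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth hyperboloidal initial data set for the vacuum Einstein equations with spherical conformal boundary is a slice of the development of a complete asymptotically flat vacuum data set. No smallness is assumed. The extension can be made stationary near spatial infinity to any given order, and it can be made Kerr to any given order precisely when the Newman--Penrose constants of the data vanish. The proof rests on a gluing theorem along null infinity, which also shows that the ten Newman--Penrose constants are the only conserved quantities of the Bondi--Sachs expansion.
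\end{abstract}

\maketitle

\section{Introduction}

Isolated gravitating systems are commonly modeled by spacetimes with a conformal boundary at null infinity \cite{Penrose}. Initial data for such a spacetime can be posed on an asymptotically flat slice, which ends at spatial infinity, or on a hyperboloidal slice, which ends on a cut of future null infinity $\scri$. Many hyperboloidal solutions of the constraint equations have been produced by the conformal method \cite{ACF,AHEM} and by gluing \cite{ILS,AILS}. The shear-free condition, which the gluing construction of \cite{AILS} is designed to preserve, is needed for such data to have a regular null infinity in their future \cite{AC}.

These constructions leave open whether the data describe an isolated system in the first place, that is, whether they occur in a spacetime that evolves from asymptotically flat data. The lack of a general link between the two Cauchy problems is pointed out in \cite[\S9.1]{Rendall}. The known results mostly go in the other direction: special asymptotically flat data are shown to evolve into smooth hyperboloidal data \cite{CD,Corvino}. A hyperboloidal end can also be replaced by an asymptotically flat one if only the dominant energy condition is required \cite{OpenAI}, but the original end is then discarded.

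In this paper we show that every smooth hyperboloidal data set occurs, unchanged, in an asymptotically flat vacuum spacetime. We also determine when this spacetime can be taken to approach the Kerr solution at spatial infinity.

The main ingredient is a gluing theorem along $\scri$. Newman and Penrose \cite{NP} found ten exactly conserved quantities there, together with infinitely many that are conserved in linearized gravity. The latter are not conserved in the full theory \cite{NP,Long}, but this does not exclude nonlinear replacements for them. The relation between conservation laws and characteristic gluing was found by Aretakis for the wave equation \cite{Aretakis}. For the Einstein equations it has been developed on null hypersurfaces of finite extent, near Minkowski or Schwarzschild data \cite{ACR,CR,CC,Sansom}. At $\scri$ we are able to glue data of any size to any finite order, and we find that the Newman--Penrose constants and the loss of mass are the only obstructions.

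\subsection{Smooth hyperboloidal data}
Let $M$ be the interior of a compact 3-manifold $\overline M$ whose boundary is a 2-sphere. A solution $(g,K)$ of the vacuum constraint equations on $M$ is a \Defn{smooth hyperboloidal data set} if it has a future development $\g$ with a smooth conformal completion. This means that there are a manifold with corners, bounded by $\overline M$ and by $\scri\cong[0,1)\times\partial M$, and a smooth defining function $\Omega$ for $\scri$, such that $\Omega^2\g$ extends to a smooth Lorentzian metric for which $\overline M$ is spacelike.

By Friedrich's theorem \cite{Friedrich}, this holds whenever $(g,K)$ induces smooth data on $\overline M$ for the conformal field equations. By \cite{AC} it holds for the constant-mean-curvature shear-free data of \cite{AHEM,AILS}, provided that their conformally rescaled fields are smooth on $\overline M$. Examples exist on every $\overline M$ \cite{ACF}.

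Near $\scri$ the development can be written in \Defn{Bondi--Sachs form}
\begin{equation}\label{BS}
\g=-\frac Vr e^{2\beta}du^2-2e^{2\beta}du\,dr+r^2\gamma_{ab}(d\theta^a-U^adu)(d\theta^b-U^bdu).
\end{equation}
Its Taylor series in $1/r$ is determined by the following fields on the sphere, each depending on $u$: the shear $C$, a mass aspect $\mu$, the angular momentum aspect $N$, and trace-free tensors $E_3,E_4,\dots$; see \S\ref{sec:BS}. We call
\[
X=(C,\mu,N,E_3,\dots,E_k)
\]
the \Defn{state of order $k$}, and we call $\dot C=\partial_uC$ the news. The \Defn{Newman--Penrose constants} are the ten components of the $\ell=2$ part of $E_4$. A series of the form \eqref{BS} that is Ricci-flat to all orders in $1/r$ is a \Defn{formal vacuum solution}.

\subsection{Statement of the main result}
Let $P_B$ denote the Bondi energy-momentum of the cut $\partial M$.

\begin{thm}\label{main}
Let $(g,K)$ be a smooth hyperboloidal data set on $M$. Let $P$ be a future timelike vector, of length $m$, such that $P-P_B$ is future timelike. Let $J\in\mathbb R^3$ and $k\geq5$.

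Then there is a smooth, complete, asymptotically flat solution $(g',K')$ of the vacuum constraint equations on $M$, equal to $(g,K)$ on any preassigned compact set, whose maximal future development $(\mathbf M,\g)$ has the following properties.
\begin{description}
\item[Embedding] $\mathbf M$ contains a spacelike hypersurface with induced data $(M,g,K)$, together with the maximal future development of these data.

\item[Null infinity] $\mathbf M$ has a smooth $\scri$ which contains $\partial M$ as a cut and whose generators are complete to the past. On all sufficiently early cuts the news vanishes and the Bondi energy-momentum is $P$.

\item[Spatial infinity] There are coordinates $(u,r,\theta)$, Bondi--Sachs to infinite order at $\scri$, in which the end of the initial slice is a level set of $t=u+r+2m\log r$. There is a $u$-independent metric $\g_*$ of the form \eqref{BS} such that, on and to the future of that slice and for all sufficiently negative $u$,
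\begin{equation}\label{main-est}
|\partial^\alpha(\g-\g_*)|\leq C_\alpha\, r^{-k}|u|^{-|\alpha|}
\end{equation}
in the Cartesian coordinates associated with $(t,r,\theta)$. The metric $\g_*$ differs by $O(r^{-3})$ from the Kerr metric with mass $m$ and angular momentum $J$. Thus these are the ADM mass and angular momentum of $(g',K')$.
\end{description}
One can arrange that $\g_*$ is the Kerr metric if and only if the Newman--Penrose constants of $(g,K)$ vanish.
\end{thm}

The condition on $P$ is essentially sharp: by the mass loss formula, $P-P_B$ is future timelike or zero in any such extension. Since $P_B$ is future causal \cite{CJL}, admissible vectors $P$ exist, and the Bondi mass is the infimum of the ADM masses of the extensions. The theorem also shows that anything which happens in the future development of smooth hyperboloidal data happens in the development of some asymptotically flat vacuum data.

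The gluing theorem on which the proof rests is the following.

\begin{thm}\label{gluing}
Let $k\geq4$, and let $X^-$ and $X^+$ be smooth states of order $k$ that have the same Newman--Penrose constants and satisfy $\max\mu^+<\min\mu^-$. Then there is a formal vacuum solution on some interval $0\leq u\leq T$, with news vanishing near the endpoints, whose state is $X^-$ at $u=0$ and $X^+$ at $u=T$.
\end{thm}

Some inequality between $\mu^\pm$ is needed, because $\mu$ is nonincreasing along each generator of $\scri$.

\begin{cor}\label{no-other}
Let $k\geq4$. Any function of the state of order $k$ that is constant along every formal vacuum solution is a function of the Newman--Penrose constants.
\end{cor}

We note two limitations. The order $k$ is arbitrary but finite, and we do not claim that the end can be made exactly Kerr. Also, data having only the finite boundary regularity allowed in \cite{AILS} are not covered. However, by \cite{AS} every polyhomogeneous constant-mean-curvature data set on $M$ is a limit, in the H\"older norms of the physical metric, of data to which Theorem \ref{main} applies. This includes the polyhomogeneous two-body data of \cite{AILS}.

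\subsection{Overview of the construction}
We regard the evolution of the state along $\scri$ as a control system in which the shear is the control. About Minkowski space the linearized system has infinitely many conservation laws. We therefore begin with a relaxed system, in which $\mu$ is a second control, as it would be if null dust were present. We linearize about a Vaidya solution and find that a decreasing mass destroys all of these laws except those for angular momentum, center of mass, and the Newman--Penrose constants. The first two can be adjusted by hand. Large data become small after rescaling a long interval of $u$. Finally, we replace the dust by rapidly oscillating gravitational waves.

Linearizing about a nontrivial trajectory to regain controllability is Coron's return method \cite{Coron}. The effect of a time-dependent mass on the higher conservation laws is known for scalar waves \cite{LO}. That oscillations imitate null dust is well known \cite{LR}, and they were used in \cite{CR} to break linear conservation laws.

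Theorem \ref{gluing} allows us to continue the expansion of the given data into the past of $\partial M$ until it becomes stationary to order $k$. We sum this expansion by Borel's lemma and remove the error by solving the Einstein equations backwards from $\scri$. Solutions have been constructed from scattering data in \cite{DHR,KK}. Our weights resemble those of \cite{HV,KK}, and the correction of a Borel sum follows the pattern of \cite{Hintz}. Because the error vanishes to infinite order at $\scri$, one elementary energy estimate suffices.

In \S\ref{sec:BS} we collect the properties of the Bondi--Sachs expansion that we need. The relaxed system is studied in \S\ref{sec:relaxed}, and Theorem \ref{gluing} is proved in \S\ref{sec:gluing}. We build the approximate spacetime in \S\ref{sec:approx} and prove Theorem \ref{main} in \S\ref{sec:proof}. The hyperbolic estimates are independent of the rest and are given in the appendix.

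\section{The Bondi--Sachs expansion}\label{sec:BS}

\subsection{Tensor fields on the sphere}
Let $q$ be the unit round metric on $S^2\subset\mathbb R^3$, with connection $D$, Laplacian $\Delta$ and position vector $\omega$. Angle brackets on indices denote the symmetric trace-free part. We write $\Pi_\ell$ for the projection onto spherical harmonics of degree $\ell$, which we call the \Defn{mode $\ell$}. One-forms have modes $\ell\geq1$, and symmetric trace-free 2-tensors have modes $\ell\geq2$, each with two parities.

For a one-form $N$ and symmetric trace-free tensors $C$, $C'$ we set
\begin{gather*}
(\mathcal SN)_{ab}=\tfrac13D_{\langle a}N_{b\rangle},\\
(\mathcal AC)_a=\tfrac14\big(D_aD^bw_b+D^bD_aw_b-D^bD_bw_a\big),\qquad w=\Div C,\\
\mathcal B(C,C')_a=\tfrac14D_b(C'^{bc}C_{ca})+\tfrac12(D_bC'^{bc})C_{ca}.
\end{gather*}
On the mode $\ell$ we have
\begin{equation}\label{modes}
D_{\langle a}(\Div C)_{b\rangle}=-\tfrac12(\ell-1)(\ell+2)C_{ab},\qquad
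\mathcal AC=\mp\tfrac14\ell(\ell+1)\Div C,
\end{equation}
with the sign given by the parity. Thus $\mathcal{SA}=\pm\frac1{24}(\ell-1)\ell(\ell+1)(\ell+2)$, while $\Pi_1\mathcal A=0$ and $\mathcal S\Pi_1=0$.

For a Killing field $Z$, integration by parts and the two-dimensional identity $C'^{bc}D_bC_{ca}=C'^{bc}D_aC_{bc}-C'_{ac}D_bC^{bc}$ give
\begin{equation}\label{flux}
\int_{S^2}Z^a\big(\mathcal B(C,C')-\mathcal B(C',C)\big)_a=-\frac12\int_{S^2}\langle C',\mathscr L_ZC\rangle .
\end{equation}

\subsection{Formal solutions}
In \eqref{BS} we have $\det\gamma=\det q$, and the expansions take the form
\begin{equation}\label{expansion}
\begin{aligned}
\gamma&=\big(1+\tfrac12|\mathcal C|^2\big)^{1/2}q+\mathcal C,\qquad \mathcal C=r^{-1}C+\sum_{n\geq3}r^{-n}E_n,\\
\beta&=O(r^{-2}),\qquad V=r-2\mu-\tfrac12D^aD^bC_{ab}+O(r^{-1}),\\
U^a&=-\tfrac12r^{-2}D_bC^{ab}\\
&\quad+r^{-3}\big(-\tfrac23N^a+\tfrac1{16}D^a|C|^2+\tfrac12C^{ab}D^cC_{bc}\big)+O(r^{-4}),
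\end{aligned}
\end{equation}
where $C$ and the $E_n$ are trace-free with respect to $q$. Thus $\mu$ is the usual mass aspect minus $\frac14D^aD^bC_{ab}$; up to sign it is the supermomentum of \cite{Moreschi}.

Write $'=\partial_r$, and let $\nabla$ be the connection of $\gamma$. The hypersurface equations are
\begin{equation}\label{hypersurface}
\begin{aligned}
\beta'&=\tfrac r{16}\gamma^{ac}\gamma^{bd}\gamma_{ab}'\gamma_{cd}',\\
(r^4e^{-2\beta}\gamma_{ab}U'^b)'&=2r^4(r^{-2}\partial_a\beta)'-r^2\nabla^b\gamma_{ab}',\\
2e^{-2\beta}V'&=\R[\gamma]-2\Delta_\gamma\beta-2|d\beta|^2_\gamma\\
&\quad+r^{-2}e^{-2\beta}\nabla_a(r^4U^a)'-\tfrac12r^4e^{-4\beta}|U'|^2_\gamma .
\end{aligned}
\end{equation}
The evolution equation states that the symmetric $\gamma$-trace-free part of
\begin{multline}\label{evolution}
r(r\dot\gamma_{ab})'-\tfrac12(rV\gamma_{ab}')'+\gamma_{ac}\nabla_b(r^2U^c)'-2e^\beta\nabla_a\nabla_be^\beta\\
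-\tfrac12r^4e^{-2\beta}\gamma_{ac}\gamma_{bd}U'^cU'^d+\tfrac12r^2\gamma_{ab}'\nabla_cU^c+r^2U^c\nabla_c\gamma_{ab}'\\
-r^2\gamma_{ac}'\gamma_{bd}(\nabla^cU^d-\nabla^dU^c)
\end{multline}
vanishes. The following is classical \cite{BBM,Sachs}. For the equations in this form see \cite{MW}, \cite[\S II.A]{FN} and \cite[\S2]{COS}.

\begin{prop}\label{prop:BS}
The equations \eqref{hypersurface} express the coefficients of $\beta$, $U$ and $V$ as polynomials in $C,\mu,N,E_n$ and their angular derivatives, without compatibility conditions. The resulting series is a formal vacuum solution if and only if
\begin{align}
\dot\mu&=-\tfrac18|\dot C|^2,\label{mu-eq}\\
\dot N&=D\mu+\mathcal AC+\mathcal B(C,\dot C),\label{N-eq}\\
\dot E_n&=F_n,\qquad n\geq3,\label{E-eq}
\end{align}
where \eqref{E-eq} is the expansion of the evolution equation.
\end{prop}

A supertranslation of the Bondi frame by a function $\alpha$ adds $\frac14\Delta(\Delta+2)\alpha$ to $\mu$, regarded as a function on $\scri$; see \cite{Moreschi} or \cite[(2.18)]{FN}. Hence the Bondi energy-momentum of any cut $u=f(\theta)$ is
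\begin{equation}\label{PB}
\frac1{4\pi}\int_{S^2}\mu(f(\theta),\theta)\,(1,\omega).
\end{equation}

\subsection{Structure of the evolution equations}
We assign a \Defn{weight} and a \Defn{height} to each field as follows:
\[
\begin{array}{c|ccccc}
&\dot C&C&\mu&N&E_n\\ \hline
\text{weight}&0&1&1&2&n\\
\text{height}&2&2&2&5&2n
\end{array}
\]
Both add under products. An angular derivative raises the height by one and leaves the weight unchanged. For $n\geq3$ let $\kappa_n=(n-1)^2/n$, and let $\mathcal D_n$ be the operator that acts on the mode $\ell$ as multiplication by
\[
d_n=\frac{(n-1)(\ell+1-n)(\ell+n)}{2(n-2)(n+1)} .
\]
This vanishes only when $\ell=n-1$.

\begin{lemma}\label{lemma:structure}\hfill
\begin{enumerate}
\item The coefficients of $r^{-n}$ in $\gamma$, $\beta$, $rU$ and $V/r$ are homogeneous of weight $n$. The function $F_n$ is a polynomial in $\dot C,C,\mu,N,E_3,\dots,E_{n-1}$ and their angular derivatives. It has weight $n-1$ and height at most $2n$, and it is affine in $\dot C$.
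\item Suppose that $\mu=m(u)$ is constant on each sphere. Modulo terms at least quadratic in $\dot C,C,N,E_3,E_4,\dots$ we have
\[
F_3=\mathcal SN+\tfrac12mC,\qquad F_{n+1}=\mathcal D_nE_n+\kappa_nmE_{n-1}\quad(n\geq3),
\]
with the convention that $E_2=0$.
\item $\Pi_2F_4=0$ identically.
\end{enumerate}
\end{lemma}

\begin{proof}
The equations are invariant when $u,r,V,U$ are multiplied by $\lambda,\lambda,\lambda,\lambda^{-1}$. This gives the statements about weights.

Next give $r,\partial_r,\nabla,U,V$ the heights $2,-2,1,-1,4$, and give $\gamma,\beta,\partial_u$ height $0$. In each of the equations \eqref{hypersurface} and in \eqref{evolution}, no term has greater height than the first. By induction, the coefficients of $r^{-n}$ in $\gamma,\beta,U,V$ have heights at most $2n$, $2n$, $2n-1$ and $2n+4$. The coefficient of $r^{1-n}$ in the evolution equation is therefore $(1-n)\dot E_n$ plus terms of height at most $2n$. Each of these terms is either free of $u$-derivatives or linear in one of $\dot C,\dot E_3,\dots,\dot E_{n-1}$. Another induction proves (1).

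For (2) we linearize about $\gamma=q$, $\beta=0$, $U=0$, $V=r-2m$. To first order $\beta=0$ and $(r^4U')'=-r^2\Div\mathcal C'$, so that
\[
(r^2U)'=\tfrac23r^{-2}N-\sum_{n\geq3}\frac{n(n-1)}{(n-2)(n+1)}r^{-n}\Div E_n .
\]
The evolution equation becomes
\[
r(r\dot{\mathcal C}_{ab})'-\tfrac12\big(r(r-2m)\mathcal C'_{ab}\big)'+D_{\langle a}(r^2U_{b\rangle})'=0 .
\]
The coefficient of $r^{-2}$ gives $F_3$. By \eqref{modes}, the coefficient of $r^{-n}$ for $n\geq3$ is, on the mode $\ell$,
\[
-n\dot E_{n+1}+\frac{n(n-1)}2\Big(\frac{(\ell-1)(\ell+2)}{(n-2)(n+1)}-1\Big)E_n+(n-1)^2mE_{n-1}.
\]
This gives $F_{n+1}$.

Finally, the Weyl component $\Psi_0$ is odd in $\mathcal C$ and involves no angular derivatives, and $E_4$ is the only odd monomial of weight $4$. So the coefficient $\Psi_0^1$ of $r^{-6}$ in $\Psi_0$ is a nonzero multiple of $E_4$. (Passing to the affine parameter used in \cite{NP} changes $r$ by $O(r^{-1})$ and does not affect $\Psi_0^1$.) Newman and Penrose \cite{NP} showed that the $\ell=2$ part of $\Psi^1_0$ is conserved. Since the arguments of $F_4$ can be prescribed freely at one value of $u$, this proves (3).
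\end{proof}

It is also shown in \cite{NP}, by a computation with the expansion, that the vanishing of these constants does not depend on the cut or on the Bondi frame.

\subsection{Stationary solutions}
For $m>0$ and any $J$, the Kerr metric has a $u$-independent Bondi--Sachs form near $\scri$ in which $C=0$, $\mu=m$, and $N=N_J$ lies in the mode $1$; see \cite[\S II.D]{FN} and \cite[Appendix C.7]{CJK}. Its Newman--Penrose constants vanish \cite{Bai}. For other values of the constants we use the following.

\begin{lemma}\label{lemma:stationary}
Let $m>0$, $J\in\mathbb R^3$, and let $G$ be a trace-free tensor in the mode $2$. There is a $u$-independent formal vacuum solution with $C=0$, $\mu=m$, $N=N_J$ and $\Pi_2E_4=G$.
\end{lemma}

\begin{proof}
Equations \eqref{mu-eq} and \eqref{N-eq} hold, and $F_3=\mathcal SN=0$. For $n\geq3$ write $F_{n+1}=\mathcal D_nE_n+Q_n$. By Lemma \ref{lemma:structure}, each monomial of $Q_n$ has weight $n$ and has at least two factors among $m,N,E_3,\dots,E_{n-1}$. Moreover $Q_3=0$, and $Q_4=\frac94mE_3+Q(N)$ with $Q$ quadratic.

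Take $E_3$ in the mode $2$, so that $F_4=0$. Suppose inductively that each field of weight $j<n$ contains only modes $\ell\leq j-1$. The highest mode of a product is at most the sum of the highest modes of its factors, so $Q_n$ contains only modes $\ell\leq n-2$. On these $\mathcal D_n$ is invertible, and we set $E_n=-\mathcal D_n^{-1}Q_n$. Since $m\neq0$, we can choose $E_3$ so that $E_4=G$.
\end{proof}

\section{The relaxed system}\label{sec:relaxed}

\subsection{Function spaces and controls}
Fix $k\geq4$ and put $s=2k$. We measure $C$ and $\mu$ in the Sobolev space $H^s=H^s(S^2)$, and we measure $Y=(N,E_3,\dots,E_k)$ in
\[
\mathcal Y=H^{s-3}\times\prod_{n=3}^kH^{s+2-2n}.
\]
Thus a field of height $j$ is measured in $H^{s+2-j}$. For $j\leq2k$ this space is an algebra, so a monomial of height at most $j$ defines a continuous polynomial map into it. We use the closed subspaces
\[
\mathcal Y_0=\{Y\in\mathcal Y:\Pi_2E_4=0\},\qquad \mathcal Y_1=\{Y\in\mathcal Y_0:\Pi_1N=0\}.
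\]

A \Defn{control} on $[0,T]$, with $T$ an integer, is a pair $(C,\mu)$ of $H^s$-valued functions such that $C$ is smooth in $u$, while $\mu$ is continuous and is smooth on each interval $[j,j+1]$. The control is \Defn{dissipative} if
\[
\dot\mu+\tfrac18|\dot C|^2<0\quad\text{on each }[j,j+1]\times S^2 .
\]

The \Defn{relaxed system} consists of \eqref{N-eq} and \eqref{E-eq} for $n\leq k$, without \eqref{mu-eq}. Given a control, it is solved in either time direction by successive integration. Hence $Y(0)\mapsto Y(T)$ is a polynomial diffeomorphism of $\mathcal Y$. It preserves $\Pi_2E_4$, and it changes $\Pi_1N$ by
\begin{equation}\label{dipole}
\Pi_1\int_0^T\big(D\mu+\mathcal B(C,\dot C)\big)\,du,
\end{equation}
which depends only on the control.

\subsection{Adjusting the angular momentum and center of mass}
Fix a smooth trace-free tensor $e_0$ that is not invariant under any nonzero Killing field. Fix $\varphi,\psi\in C_c^\infty(0,1)$ with $\int\varphi=\int\dot\varphi\psi=1$. Let $\xi=(Z,\zeta)$, where $Z$ is a Killing field and $\zeta$ is a function in the mode $1$. Given constants $m_0>m_1$, we define a control on $[0,\tau]$ by
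\begin{equation}\label{stage2}
\begin{aligned}
C&=\varphi(u/\tau)\,e_0+\psi(u/\tau)\,\mathscr L_Ze_0,\\
\mu&=m_0+(m_1-m_0)u/\tau+\tau^{-1}\varphi(u/\tau)\,\zeta .
\end{aligned}
\end{equation}

\begin{lemma}\label{lemma:dipole}
For the control \eqref{stage2}, the quantity \eqref{dipole} does not depend on $\tau$, and it is a linear isomorphism from the space of $\xi$ onto the one-forms in the mode $1$. For each $\xi$, the control is dissipative if $\tau$ is large enough.
\end{lemma}

\begin{proof}
The quantity \eqref{dipole} equals
\[
D\zeta+\Pi_1\big(\mathcal B(\mathscr L_Ze_0,e_0)-\mathcal B(e_0,\mathscr L_Ze_0)\big).
\]
By \eqref{flux}, its pairing with a Killing field $Z'$ is $\frac12\int\langle\mathscr L_{Z'}e_0,\mathscr L_Ze_0\rangle$. This is a positive definite form in $(Z,Z')$, so the map is injective, and hence bijective. Finally, $\dot\mu+\frac18|\dot C|^2=(m_1-m_0)/\tau+O(\tau^{-2})$.
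\end{proof}

\subsection{Adjusting the remaining coefficients}
Fix constants $m_1>m_2$. Choose a function
\[
m(u)=a_1+a_2\exp(-a_3u),\qquad a_1\neq0,\quad a_2,a_3>0,
\]
with $m(0)=m_1$ and $m(1)=m_2$. Then $\dot m<0$, and
\begin{equation}\label{transcendental}
p_1m+p_2\dot m=0\ \text{ with polynomials $p_1,p_2$ implies }\ p_1=p_2=0.
\end{equation}

We first study the following linear system on $[0,1]$, with control $\hat C$. It is written for the mode $\ell\geq2$, with $\hat E_2=0$, and only the equations for $\hat N,\hat E_3,\dots,\hat E_k$ are retained. The mode $1$ of $\hat N$ is constant.
\begin{equation}\label{limit}
\begin{aligned}
\partial_u\hat N&=\mathcal A\hat C,\qquad \partial_u\hat E_3=\mathcal S\hat N,\\
\partial_u\hat E_{n+1}&=d_n\hat E_n\qquad(n\geq3,\ n\neq\ell+1,\ell+2),\\
\partial_u\hat E_{\ell+2}&=\kappa_{\ell+1}m\hat E_\ell,\\
\partial_u\hat E_{\ell+3}&=d_{\ell+2}\hat E_{\ell+2}+\kappa_{\ell+2}m\hat E_{\ell+1}.
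\end{aligned}
\end{equation}

\begin{lemma}\label{lemma:linear}
There are finitely many $\phi_i\in C_c^\infty(0,1)$ with disjoint supports, and bounded rotation-equivariant linear maps $c_i\colon\mathcal Y_1\to H^s$, with the following property. For each $y\in\mathcal Y_1$, the solution of \eqref{limit} with control $\hat C_y=\sum_i\phi_i\,c_i(y)$ and $\hat Y(0)=0$ has $\hat Y(1)=y$.
\end{lemma}

\begin{proof}
The system decouples into scalar systems, one for each harmonic, and their coefficients depend only on $\ell$ and the parity.

Consider first a mode $2\leq\ell\leq k-2$, and allow any $\hat C\in C_c^\infty(0,1)$. We claim that all final values can be prescribed, except that $\hat E_4(1)=0$ when $\ell=2$.

The values $\hat N(1),\hat E_3(1),\dots,\hat E_{\ell+1}(1)$ are nonzero multiples of the moments $\int(1-u)^j\hat C\,du$ for $0\leq j\leq\ell-1$, so they can be prescribed. To treat the others, let $\chi\in C_c^\infty(0,1)$ and take $\hat C$ to be the multiple of $\chi^{(\ell)}$ for which $\hat E_{\ell+1}=\chi$. Then the values just listed vanish. If $\ell\geq3$ we also have $\hat E_\ell=\dot\chi/d_\ell$. Put
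\[
A_\ell=\frac{\ell(\ell-2)}{\ell-1},\qquad
B_\ell=d_{\ell+2}A_\ell+\kappa_{\ell+2}=\frac{(\ell+1)^2(2\ell+1)}{(\ell-1)(\ell+2)(\ell+3)} .
\]
Here $A_2=0$, and $A_\ell=\kappa_{\ell+1}/d_\ell$ for $\ell\geq3$. We obtain
\[
\hat E_{\ell+2}=A_\ell\Big(m\chi-\int_0^u\dot m\chi\Big),\qquad
\partial_u\hat E_{\ell+3}=B_\ell\,m\chi-d_{\ell+2}A_\ell\int_0^u\dot m\chi .
\]
Thus $\hat E_{\ell+2}(1)=-A_\ell\int\dot m\chi$, and for $j\geq0$ the value $\hat E_{\ell+3+j}(1)$ is a nonzero multiple of
\[
\int_0^1\Big(B_\ell\,m\,\frac{(1-u)^j}{j!}-d_{\ell+2}A_\ell\,\dot m\,\frac{(1-u)^{j+1}}{(j+1)!}\Big)\chi\,du .
\]
Since $B_\ell\neq0$, property \eqref{transcendental} shows that these functionals of $\chi$ are linearly independent, once the first is omitted for $\ell=2$. This proves the claim.

The vector of final values is the integral of $\hat C$ against a continuous kernel. By the claim, the values of this kernel at finitely many points of $(0,1)$ span the target. Choose at least $k-1$ distinct points that serve for all $\ell\leq k-2$ and both parities, and let the $\phi_i$ be narrow bumps of integral one at these points. The claim then remains true for controls in the span of the $\phi_i$. This defines the $c_i$ on the modes $\ell\leq k-2$.

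On the modes $\ell\geq k-1$ we have $\hat N(1)=\mathcal A\int\hat C\,du$ and
\[
\hat E_n(1)=\mathcal D_{n-1}\cdots\mathcal D_3\,\mathcal{SA}\int_0^1\frac{(1-u)^{n-2}}{(n-2)!}\,\hat C\,du .
\]
On these modes the operators in front of the integrals are isomorphisms from $H^s$ onto the corresponding factors of $\mathcal Y$. If the bumps are narrow enough, the matrix with entries $\int(1-u)^j\phi_i$, $0\leq j\leq k-2$, has rank $k-1$. A right inverse of this matrix completes the definition of the $c_i$.
\end{proof}

For an integer $\tau'=1/\epsilon$ and for $y\in\mathcal Y_1$, we define a control on $[0,\tau']$ by
\begin{equation}\label{stage3}
C(u)=\epsilon\,\hat C_y(\epsilon u),\qquad \mu(u)=m(\epsilon u).
\end{equation}
The $\phi_i$ have disjoint supports and $\int\phi_i\dot\phi_i=0$, so \eqref{dipole} vanishes. Hence $Y(\tau')-Y(0)\in\mathcal Y_1$ for every solution driven by this control.

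\begin{prop}\label{prop:long}
Let $Y^0,Y^1\in\mathcal Y$ with $Y^1-Y^0\in\mathcal Y_1$. If $\tau'$ is large enough, there is $y_*\in\mathcal Y_1$ for which the control \eqref{stage3} is dissipative and takes $Y^0$ to $Y^1$. Furthermore, the map $y\mapsto Y(\tau')-Y^1$ from $\mathcal Y_1$ to itself has invertible derivative at $y_*$.
\end{prop}

\begin{proof}
By homogeneity, the fields $\epsilon^2N$ and $\epsilon^nE_n$, regarded as functions of $\epsilon u\in[0,1]$, solve the relaxed system with control $(\epsilon^2\hat C_y,\epsilon m)$. Define $\hat Y$ by $\hat N=N$ and
\[
\epsilon^n\Pi_\ell E_n=\begin{cases}\epsilon^2\,\Pi_\ell\hat E_n,& n\leq\ell+1,\\ \epsilon^3\,\Pi_\ell\hat E_n,& n\geq\ell+2.\end{cases}
\]
In the rescaled system, the terms that were neglected in Lemma \ref{lemma:structure}(2) are divisible by $\epsilon^4$, as is $\mathcal B(C,\dot C)$. Also $d_{\ell+1}=0$. It follows that the equations for $\hat Y$ depend polynomially on $\epsilon$ and reduce to \eqref{limit} at $\epsilon=0$.

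The rescaled boundary values $\hat Y^0$ and $\hat Y^1$ also depend polynomially on $\epsilon$, because the second case above occurs only for $n\geq4$. Therefore
\[
(\epsilon,y)\mapsto\hat Y(1)-\hat Y^1\in\mathcal Y_1
\]
is a smooth map. By Lemma \ref{lemma:linear}, at $\epsilon=0$ it equals $y$ plus a constant. The implicit function theorem gives a nondegenerate zero $y_*$, bounded as $\epsilon\to0$. For this value $\dot\mu+\frac18|\dot C|^2=\epsilon\dot m+O(\epsilon^4)<0$.
\end{proof}

\section{Gluing along null infinity}\label{sec:gluing}

\subsection{High-frequency waves}
Choose smooth trace-free tensors $e_1,\dots,e_5$ with $\sum|e_i|^2\equiv1$. A suitably scaled orthonormal basis for one parity of the mode $2$ will do. Choose smooth $1$-periodic functions $\varphi_1,\dots,\varphi_5$ with disjoint supports, vanishing near the integers, such that $\int_0^1\dot\varphi_i^2=8$. Then $e=\sum\varphi_ie_i$ satisfies $\frac18\int_0^1|\dot e|^2=1$ at every point of $S^2$.

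Let $\mathcal W$ be the Banach space of pairs $(C,a)$, where $C\in C^2([0,T];H^s)$ and $a$ is a scalar function of class $C^1([j,j+1];H^s)$ on each unit interval. Fix initial values of $\mu$ and $Y$. Define $\mu$ by $\dot\mu=-\frac18|\dot C|^2-a^2$, solve the relaxed system, and put
\[
\Phi(C,a)=(\mu(T),Y(T))\in H^s\times\mathcal Y .
\]
The case $a=0$ is the vacuum system, and it makes sense for $C$ of class $C^1$. For a positive integer $\lambda$ set
\begin{equation}\label{Clambda}
C^\lambda=C+\lambda^{-1}a\,e(\lambda u).
\end{equation}

\begin{lemma}\label{lemma:oscillation}
As $\lambda\to\infty$, the maps $(C,a)\mapsto\Phi(C^\lambda,0)$ converge to $\Phi$ in $C^1$ on bounded subsets of $\mathcal W$.
\end{lemma}

\begin{proof}
All estimates below are uniform in $u$ and on bounded sets. We have $C^\lambda-C=O(\lambda^{-1})$ and $\dot C^\lambda=O(1)$ in $H^s$, and
\[
\tfrac18|\dot C^\lambda|^2-\tfrac18|\dot C|^2-a^2=a^2\big(\tfrac18|\dot e(\lambda u)|^2-1\big)+\tfrac14a\langle\dot C,\dot e(\lambda u)\rangle+O(\lambda^{-1}).
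\]
The periodic factors have mean zero. Integrating by parts on each unit interval gives $\mu^\lambda-\mu=O(\lambda^{-1})$.

Each remaining equation has the form $\dot X_n=P(X)+Q(X)\dot C$, where $X$ denotes the fields of lower weight. Suppose that $X^\lambda-X=O(\lambda^{-1})$ for these. Then
\[
\dot X_n^\lambda-\dot X_n=Q(X)\,\partial_u(C^\lambda-C)+O(\lambda^{-1}).
\]
Since $\dot X$ is bounded, another integration by parts gives $X_n^\lambda-X_n=O(\lambda^{-1})$. The bound on heights in Lemma \ref{lemma:structure} ensures that this holds in the norm of $\mathcal Y$.

Thus the maps converge uniformly on bounded sets. They are polynomials of degree bounded independently of $\lambda$, so their derivatives converge as well, by interpolation along lines.
\end{proof}

\subsection{Proof of Theorem \ref{gluing}}
Write $X^\pm=(C^\pm,\mu^\pm,Y^\pm)$, and choose constants with
\[
\max\mu^+<m_2<m_1<m_0<\min\mu^- .
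\]
Let $\chi$ be a smooth function on $[0,1]$ that equals $1$ near $0$ and $0$ near $1$. We concatenate four controls, depending on a parameter $p=(b,\xi,y)$, where $b\in H^s$ is a function.
\begin{enumerate}
\item On an interval of length $\tau_1$, take $C=\chi(u/\tau_1)C^-$, and let $\mu$ pass linearly from $\mu^-$ to $m_0$.
\item Use \eqref{stage2}, with parameter $\xi$.
\item Use \eqref{stage3}, with parameter $y$.
\item On an interval of length $\tau_1$, take $C=(1-\chi(u/\tau_1))C^+$, and let $\mu$ pass linearly from $m_2$ to $\mu^++b$.
\end{enumerate}
Fix an integer $\tau_1$ so large that stages (1) and (4) are dissipative for $b=0$. This is possible because $-\dot\mu$ is of size $\tau_1^{-1}$ while $|\dot C|^2=O(\tau_1^{-2})$.

Let $Y^1$ be the point that stage (4), with $b=0$, takes to $Y^+$. By Lemma \ref{lemma:dipole} we can choose $\xi_*$, and then $\tau$, so that stage (2) is dissipative and stages (1) and (2) take $Y^-$ to a point $Y^0$ with $\Pi_1N^0=\Pi_1N^1$. The Newman--Penrose constants of $X^\pm$ agree, so $Y^1-Y^0\in\mathcal Y_1$. Choose $\tau'$ and $y_*$ by Proposition \ref{prop:long}. Let $T$ be the total length of the four stages, and put $p_*=(0,\xi_*,y_*)$.

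For the solution starting from $Y^-$, define
\[
\mathcal F(p)=(\mu(T)-\mu^+,\,Y(T)-Y^+)\in H^s\times\mathcal Y_0 .
\]
Then $\mathcal F(p_*)=0$. The derivative of $\mathcal F$ at $p_*$ is triangular and invertible, for the following reasons. The first component of $\mathcal F$ is $b$. For $b=0$, the quantity $\Pi_1N(T)$ is an invertible affine function of $\xi$ alone. For $b=0$ and $\xi=\xi_*$, the map $y\mapsto Y(T)-Y^+\in\mathcal Y_1$ has invertible derivative at $y_*$, by Proposition \ref{prop:long} and because stage (4) is a diffeomorphism that permutes the cosets of $\mathcal Y_1$.

The control is dissipative for $p$ near $p_*$. So with $a=(-\dot\mu-\frac18|\dot C|^2)^{1/2}$, the pair $(C,a)\in\mathcal W$ depends smoothly on $p$. By Lemma \ref{lemma:oscillation}, the maps
\[
\mathcal F_\lambda(p)=\Phi(C^\lambda,0)-(\mu^+,Y^+)\in H^s\times\mathcal Y_0
\]
converge to $\mathcal F$ in $C^1$ near $p_*$. Hence for some large $\lambda$ the map $\mathcal F_\lambda$ has a zero $p_\lambda$ at which its derivative is invertible.

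It remains to show that $p_\lambda$ is smooth. We use an equivariance argument of the kind introduced in \cite{EM}. Regard $\mathcal F_\lambda$, followed by the projection onto $H^s\times\mathcal Y_0$, as a function also of $\mathbf d=(X^-,X^+,e_0,\dots,e_5)$, with the components of $\mathbf d$ in $H^{s+1}$. This function is smooth, and it is equivariant under $SO(3)$. For a rotation $O$ near the identity, $Op_\lambda$ is thus the unique zero near $p_\lambda$ that corresponds to $O\mathbf d$. Since $\mathbf d$ consists of smooth tensors, the implicit function theorem shows that $O\mapsto Op_\lambda$ is smooth. So all iterated Lie derivatives of $p_\lambda$ along Killing fields lie in the same Sobolev spaces as $p_\lambda$, and $p_\lambda$ is smooth.

Because $e(\lambda u)$ vanishes near the integers, the shear \eqref{Clambda} is smooth on $[0,T]\times S^2$ and equals $C^\pm$ near the endpoints. Choosing any initial values for the $E_n$ with $n>k$, we obtain the required formal solution. \qed

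\begin{proof}[Proof of Corollary \ref{no-other}]
Given two states with the same Newman--Penrose constants, take a third with these constants and with $\mu$ a large constant. Theorem \ref{gluing} joins it to each of the other two.
\end{proof}

\section{The approximate spacetime}\label{sec:approx}
We now fix $(g,K)$, $P$, $J$ and $k$ as in Theorem \ref{main}.

\subsection{Extension of the formal solution}
Every Bondi frame on $\scri$ extends to coordinates in which the development $\g$ has the form \eqref{BS}, with coefficients that are smooth in $(u,1/r,\theta)$ and have Taylor series \eqref{expansion}; see \cite{TW,MW}. These coordinates are built from the null geodesics that leave $\scri$, so they are smooth up to $\overline M$. They cover a region
\[
\mathcal V=\{\varphi(1/r,\theta)\leq u\leq f(\theta)+\delta,\ r\geq r_0\},\qquad f=\varphi(0,\cdot),
\]
in which $M$ is the graph $u=\varphi$ of a smooth function.

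\begin{lemma}\label{lemma:frame}
There is a Bondi frame in which $P=(m,0,0,0)$ and $\mu<m$ on $\partial M$.
\end{lemma}

\begin{proof}
Start in a rest frame of $P$, and write $Q=P-P_B=(Q^0,\vec Q)$. The positive function $\nu=|Q|^4(Q^0-\vec Q\cdot\omega)^{-3}$ satisfies $\frac1{4\pi}\int\nu\,(1,\omega)=Q$. By \eqref{PB}, the function $m-\mu|_{\partial M}-\nu$ contains no modes $\ell\leq1$. It therefore equals $\frac14\Delta(\Delta+2)\alpha$ for some smooth $\alpha$. After supertranslating by $\alpha$ we have $\mu|_{\partial M}=m-\nu$.
\end{proof}

We use this frame, and we translate $u$ so that $f+\delta\leq-2$.

\begin{prop}\label{prop:formal}
The Taylor series of $\g$ extends to a formal vacuum solution on $\{u\leq f+\delta\}$. For some $u_1<\min f-2$, its state of order $k$ for $u\leq u_1$ is that of a $u$-independent formal vacuum solution with $C=0$, $\mu=m$ and $N=N_J$. If the Newman--Penrose constants of $(g,K)$ vanish, the latter can be taken to be the Kerr solution.
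\end{prop}

\begin{proof}
Extend $\dot C$ smoothly to $u<f$, and cut it off within a short distance of the cut. Then integrate \eqref{mu-eq}--\eqref{E-eq} from the cut, one equation after another. If the distance is short enough, the state $X^+$ at some $u_0<\min f-2$ still satisfies $\mu^+<m$.

Let $X^-$ be the state of the solution given by Lemma \ref{lemma:stationary} with the same Newman--Penrose constants as $X^+$. If these vanish, use the Kerr solution instead. For $u_1=u_0-T\leq u\leq u_0$, redefine $C$ to be the shear given by Theorem \ref{gluing}, and set $C=0$ for $u\leq u_1$. Now integrate all the equations backwards from $u_0$. The state of order $k$ equals $X^-$ at $u_1$, and hence at all earlier times.
\end{proof}

Let $\g_*$ be the Kerr metric in the last case. Otherwise let $\g_*$ be the metric \eqref{BS} obtained from Borel sums in $1/r$ of the stationary series for $\mathcal C,\beta,U,V$. In both cases $du$ is null for $\g_*$, and $\Ric[\g_*]$ vanishes to infinite order as $r\to\infty$. The coefficients of weight at most $2$ depend only on $(C,\mu,N)$, so $\g_*$ differs from the Kerr metric by $O(r^{-3})$.

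\subsection{Summation of the series}
From now on, components and derivatives refer to the Cartesian coordinates $(t,x)$ on $\mathbb R^4$, where
\[
t=u+r+2m\log r,\qquad x=r\omega,
\]
and $\boldsymbol\eta$ is the Minkowski metric in these coordinates. We set
\[
\sigma=-u,\qquad z=\sigma/r,\qquad w=1/\sigma,
\]
and for large $R$ we let
\[
\mathcal R=\{t\geq R,\ r\geq r_0,\ u\leq\varphi\}.
\]
This is the region between $M$ and the slice $t=R$. On $\{t\geq R,\ \sigma\geq1\}$ the radius $r$ is large and $z\leq2$. We write $\lesssim$ for inequalities whose constants are independent of the point and of large $R$.

\begin{prop}\label{prop:approx}
For large $R$ there is a smooth metric $\g_0$ on $\{t\geq R\}$, independent of $R$, with the following properties.
\begin{enumerate}
\item $\g_0=\boldsymbol\eta$ where $\sigma\leq2$, and $\g_0=\g$ where $\varphi\leq u\leq f+\delta/3$. For $u\leq f+\delta/3$, its Taylor series in $1/r$ is the formal solution of Proposition \ref{prop:formal}.
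\item $|\partial^\alpha(\g_0-\boldsymbol\eta)|\lesssim r^{-1}\sigma^{-|\alpha|}$ where $\sigma\geq1$.
\item On $\mathcal R$ we have $|\g_0^{-1}(du,du)|\lesssim r^{-2}$ and, for every $L$,
\[
|\partial^\alpha\Ric[\g_0]|\lesssim z^L\sigma^{-k-3-|\alpha|}.
\]
\item $|\partial^\alpha(\g_0-\g_*)|\lesssim r^{-k}\sigma^{-|\alpha|}$ where $u\leq u_1$.
\end{enumerate}
\end{prop}

\begin{proof}
For $u\leq u_1$, the difference between $E_n$ and its stationary value vanishes if $n\leq k$. If $n>k$, this difference is a polynomial in $u$ of degree at most $n-k-1$. This follows by induction from \eqref{E-eq}, because $F_n$ has weight $n-1$.

Write the components of the formal solution minus $\g_*$ as $\sum_{n\geq1}r^{-n}p_n(u,\theta)$. By Lemma \ref{lemma:structure}(1), the $p_n$ have the same two properties. Consequently
\[
r^{-n}p_n=z^nw^{k+1}\hat p_n(w,\theta),
\]
where $\hat p_n$ is smooth up to $w=0$. Borel's lemma in the variable $z$ gives a tensor
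\[
\g_1=\g_*+zw^{k+1}H(z,w,\theta),
\]
with $H$ smooth up to $z=0$ and $w=0$, whose Taylor series is the formal solution.

On $\mathcal V$, the difference $\g-\g_1$ vanishes to infinite order at $1/r=0$. Extend it across $u=\varphi$ by applying Seeley's extension operator \cite{Seeley} in the variable $u-\varphi$. This preserves the vanishing, and we may take the extension to be supported in $u\geq\varphi-1$. Add it to $\g_1$. Then use a cutoff function of $u-f$ to interpolate to $\boldsymbol\eta$ in the region $f+\delta/3\leq u\leq f+2\delta/3$. This defines $\g_0$ and proves (1).

In the coordinates $(z,w,\theta)$, the vector fields $\sigma\partial_t$ and $\sigma\partial_{x^i}$ are smooth and are tangent to both $\{z=0\}$ and $\{w=0\}$. Since $1/r=zw$, and $\g_0-\boldsymbol\eta$ is a smooth multiple of $zw$, we obtain (2). For $u\leq u_1$, the difference $\g_0-\g_*$ is a smooth multiple of $(zw)^{k+1}$, which gives (4).

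For $u\leq f+\delta/3$, the quantities $\sigma^2\Ric[\g_0]$ and $\g_0^{-1}(du,du)$ are smooth functions of $(z,w,\theta)$ that vanish to infinite order at $z=0$. They differ by smooth multiples of $w^{k+1}$ from the corresponding quantities for $\g_*$, which vanish to infinite order at $w=0$. So for every $L$ they are smooth multiples of $z^Lw^{k+1}$. This proves (3).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

For large $R$, Proposition \ref{prop:correction} in the appendix provides a smooth tensor $h$ on $\{t\geq R\}$, supported in $\mathcal R$, such that $\g=\g_0+h$ is Ricci-flat on $\mathcal R$ and
\begin{equation}\label{h-est}
|\partial^\alpha h|\leq C_{\alpha,L}\,z^L\sigma^{-k-|\alpha|}\quad\text{for all $\alpha$ and $L$.}
\end{equation}
Just to the future of $M$, this metric agrees with the development of $(g,K)$. We may therefore attach $\mathcal R$ along $M\cap\{t\geq R\}$ to the maximal future development $\mathbf M^+$ of $(g,K)$, and the result is a smooth vacuum metric.

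We first construct the asymptotically flat slice. Let $T_1=u-\varphi$ and $T_2=t-R-1$. Near the sphere $\{T_1=T_2=0\}$, both functions have timelike differential, with the same time orientation. Let $T_*\geq\max(T_1,T_2)$ be a regularized maximum, which equals the maximum where $|T_1-T_2|$ exceeds a small constant, and whose differential is a convex combination of $dT_1$ and $dT_2$. Then
\[
M'=\big(M\smallsetminus\mathcal R\big)\cup\big(\mathcal R\cap\{T_*=0\}\big)
\]
is a smooth spacelike hypersurface. Since $\partial_tT_*=1$, its outer part is a graph over the $x$-coordinates, so $M'$ is diffeomorphic to $M$. It agrees with $M$ on a compact set that can be made as large as we like by increasing $R$. It agrees with $\{t=R+1\}$ near infinity. Let $(g',K')$ be the data induced on $M'$.

Consider the spacetime $\mathbf M^+\cup(\mathcal R\cap\{T_*\geq0\})$. A past-inextendible causal curve that starts in $\mathbf M^+$ reaches $M$. There it either meets $M'$ or enters $\mathcal R$. A past-directed causal curve in $\mathcal R$ cannot return to the spacelike hypersurface $M$. Along it $t$ decreases and $|dx/dt|$ is bounded, so it reaches $M'$. Thus this spacetime is a future development of $(g',K')$, and it embeds in the maximal one \cite{Ringstrom}. This proves the embedding statement.

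By \eqref{h-est}, on bounded intervals of $u$ the tensor $h$ and all its derivatives decay faster than any power of $r$. Hence $r^{-2}\g$ extends smoothly to $1/r=0$ for all $u\leq f+\delta/3$, and its Taylor series there is given by the formal solution of Proposition \ref{prop:formal}. For $u\leq u_1$ we have $C=0$ and $\mu=m$. This proves the statement about null infinity.

The estimate \eqref{main-est} follows from Proposition \ref{prop:approx}(4) and from \eqref{h-est} with $L=k$. On the end of $M'$ the function $|u|$ is comparable to $r$. So $(g',K')$ agrees with the data on the corresponding slice of the Kerr metric, up to errors $O(r^{-3})$ in $g'$ and $O(r^{-4})$ in $K'$, with the corresponding bounds on derivatives. In particular $(g',K')$ is complete and asymptotically flat, with ADM mass $m$ and angular momentum $J$.

If the Newman--Penrose constants of $(g,K)$ vanish, we have chosen $\g_*$ to be the Kerr metric. Conversely, suppose that \eqref{main-est} holds with $\g_*$ the Kerr metric. Since $k\geq5$, the coefficient $E_4$ on early cuts is that of the Kerr solution. So the constants vanish on those cuts, and therefore also on $\partial M$. \qed

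\appendix

\section{Solving the Einstein equations from null infinity}

We keep the notation of \S\ref{sec:approx} and put $v=2t+\sigma$. On $\mathcal R$ we have $2\leq\sigma\leq v$, and $v$ is comparable to $r$.

\begin{prop}\label{prop:correction}
If $R$ is large enough, there is a smooth symmetric tensor $h$ on $\{t\geq R\}$ that is supported in $\mathcal R$ and satisfies \eqref{h-est}, and for which $\g_0+h$ is a Ricci-flat Lorentzian metric on $\mathcal R$.
\end{prop}

\subsection{A weighted estimate}
For a metric $\g$ we write $\Box=\g^{\alpha\beta}\partial_\alpha\partial_\beta$.

\begin{lemma}\label{lemma:energy}
Let $B\geq1$ and $t_1\geq R\geq R_0(B)$. Suppose that on $\mathcal R\cap\{t\geq t_1\}$
\[
|\g-\boldsymbol\eta|+\sigma|\partial\g|\leq Br^{-1},\qquad|\g^{-1}(du,du)|\leq Br^{-2}.
\]
Let $a\in\mathbb R$ and $A\geq A_0(a,B)$, and let $\|\cdot\|$ be the $L^2$ norm on $\{t\geq t_1\}$ with weight $W=(v/\sigma)^A\sigma^a$. Then every smooth function $\psi$ on $\{t\geq t_1\}$ with compact support in $\mathcal R$ satisfies
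\[
\|\psi\|+\|\sigma\partial\psi\|\leq\frac{24}A\,\|v\sigma\Box\psi\| .
\]
The function $\psi$ need not vanish at $t=t_1$.
\end{lemma}

\begin{proof}
Consider the energy current
\[
j^\alpha=\tfrac12\delta^\alpha_0\,\g^{\beta\gamma}\partial_\beta\psi\,\partial_\gamma\psi-\g^{\alpha\beta}\partial_\beta\psi\,\partial_t\psi .
\]
For $R_0$ large we have $j^0\geq\frac14|\partial\psi|^2$ and $|j|\leq c|\partial\psi|^2$, with $c$ an absolute constant, and
\[
|\partial_\alpha j^\alpha+\partial_t\psi\,\Box\psi|\leq cBr^{-1}|\partial\psi|^2 .
\]
Since $\partial_t$ is timelike, $j$ is nonnegative on causal covectors that have the time orientation of $dt$. The covector $du+Br^{-2}dt$ is of this kind, because $\g^{-1}(du,dt)\leq-\frac12$. Hence $j(du)\geq-Br^{-2}j^0$.

For $W_1=v\sigma^2W$ we compute
\[
d\log W_1=\frac{2(A+1)}v\,dt+(A-a-2)\Big(\frac1\sigma-\frac1v\Big)du-\frac{a+3}v\,du .
\]
Here $0\leq\sigma^{-1}-v^{-1}\leq1$, and $Br^{-2}\leq(4v)^{-1}$ for $R_0$ large. So for $A\geq A_0(a,B)$ we find
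\[
\partial_\alpha(W_1j^\alpha)\geq W_1\Big(\frac A{8v}|\partial\psi|^2-|\partial\psi|\,|\Box\psi|\Big).
\]
The integral of the left side over $\{t\geq t_1\}$ is $-\int_{t=t_1}W_1j^0\leq0$. The Cauchy--Schwarz inequality then gives $\|\sigma\partial\psi\|\leq8A^{-1}\|v\sigma\Box\psi\|$.

Finally, $\partial_t(\sigma W)\geq W$ if $A\geq a+2$. Integrating $\partial_t(\sigma W\psi^2)$ in the same way gives $\|\psi\|\leq2\|\sigma\partial\psi\|$.
\end{proof}

For tensors supported in $\mathcal R$ we use the norms
\[
\|\psi\|_{n,A}^2=\sum_{|\alpha|\leq n}\int_{t\geq t_1}(v/\sigma)^A\sigma^{2k-4+2|\alpha|}\,|\partial^\alpha\psi|^2\,dt\,dx,
\]
which increase with $A$. At a point of $\mathcal R$, apply the Sobolev inequality on a cube of side $\sigma/20$ that has this point on its bottom face. This gives
\begin{equation}\label{sobolev}
\sigma^{|\alpha|}|\partial^\alpha\psi|\leq C_{\alpha,A}\,\sigma^{-k}(\sigma/v)^{A/2}\,\|\psi\|_{|\alpha|+3,A}.
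\end{equation}

\subsection{Proof of Proposition \ref{prop:correction}}
Let $\mathbf F$ equal $\Ric[\g_0]$ on $\mathcal R$ and zero elsewhere. It is smooth, because $\g_0$ is Ricci-flat just to the future of $M$. By Proposition \ref{prop:approx}(3), for large $L$ the integrand of $\|v\sigma\mathbf F\|_{n,A}^2$ is $O(z^L\sigma^{-6})$. The volume element is $r^2dr\,d\sigma\,d\omega$, and $r\geq\sigma/2$. Hence these norms are finite, and they tend to zero as $R\to\infty$.

For $\g=\g_0+h$, with Levi-Civita connection $\nabla$, define the gauge one-form
\[
\Upsilon_\alpha=\g_{\alpha\beta}\,\g^{\gamma\delta}\big(\Gamma[\g]-\Gamma[\g_0]\big)^\beta_{\gamma\delta}
\]
and consider the reduced equation
\begin{equation}\label{reduced}
\Ric[\g]_{\alpha\beta}-\nabla_{(\alpha}\Upsilon_{\beta)}=\Ric[\g_0]_{\alpha\beta}-\mathbf F_{\alpha\beta}.
\end{equation}
It has the form
\begin{equation}\label{wave}
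\Box h=2\mathbf F+\mathcal Q(h).
\end{equation}
Here $\mathcal Q(h)$ is a sum of terms $\partial^2\g_0\cdot h$, $\partial\g_0\cdot\partial\g_0\cdot h$, $\partial\g_0\cdot\partial h$ and $\partial h\cdot\partial h$, with coefficients that are smooth functions of $(\g_0,h)$.

\subsubsection*{The truncated problem}
Let $\chi$ be a smooth function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Replace $\mathbf F$ by $\chi(v/T)\mathbf F$, and solve \eqref{wave} towards the past with zero Cauchy data at $t=2T$. We use the standard local theory of quasilinear wave equations \cite{Ringstrom}.

The hypersurface $M$ is spacelike, so future-directed $\g_0$-causal curves cannot enter $\mathcal R$ from outside. By local uniqueness, the solution $h$ is therefore supported in $\mathcal R$. By finite speed of propagation its support is compact.

Suppose that $h$ exists on $\{t\geq t_1\}$ and satisfies
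\begin{equation}\label{bootstrap}
\sigma^{|\alpha|}|\partial^\alpha h|\leq r^{-2},\qquad|\alpha|\leq4 .
\end{equation}
By Proposition \ref{prop:approx}, Lemma \ref{lemma:energy} then applies with a constant $B$ that depends only on $\g_0$.

Let $n\geq8$, and apply $\partial^\alpha$ with $|\alpha|\leq n-1$ to \eqref{wave}. Apart from the source term, $v\sigma^{1+|\alpha|}\Box\partial^\alpha h$ is $v/\sigma$ times a sum of products with bounded coefficients. Each product has at least two factors, of the forms
\[
\sigma^{|\beta|}\partial^\beta\g_0\quad(|\beta|\geq1),\qquad \sigma^{|\beta|}\partial^\beta h\quad(|\beta|\leq n).
\]
At least one factor is of the second kind, and there are at most $n+1$ derivatives in all. So all factors of the second kind, except the highest, carry at most $(n+1)/2$ derivatives.

Suppose that these lower factors are $O(r^{-1})$. The factors of the first kind are also $O(r^{-1})$, and $v/(\sigma r)$ is bounded. Applying Lemma \ref{lemma:energy} to $\partial^\alpha h$ with $a=2k-4+2|\alpha|$, we obtain for large $A$
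\begin{equation}\label{closing}
\|h\|_{n,A}\leq\frac{C_n}A\big(\|v\sigma\mathbf F\|_{n-1,A}+\|h\|_{n,A}\big),
\end{equation}
where $C_n$ is independent of $A$, $T$ and $t_1$.

For $n=8$, the required bound on the lower factors is \eqref{bootstrap}, and $C_8$ is also independent of $R$. Fix $A\geq4$ large enough to absorb the last term of \eqref{closing}. Since $k\geq2$, the inequality \eqref{sobolev} gives
\[
\sigma^{|\alpha|}|\partial^\alpha h|\leq Cv^{-2}\|v\sigma\mathbf F\|_{7,A},\qquad|\alpha|\leq5 .
\]
For large $R$ this strictly improves \eqref{bootstrap}. So $h$ exists on all of $\{t\geq R\}$, for every $T$.

For $n\geq9$ we have $\lfloor(n+1)/2\rfloor\leq n-4$. The required bound on the lower factors then follows from \eqref{sobolev} and the estimate for $n-1$. By induction, every norm $\|h\|_{n,A}$ is bounded independently of $T$. As $T\to\infty$, a subsequence converges smoothly on compact sets to a solution of \eqref{reduced} that is supported in $\mathcal R$ and has all these norms finite. By \eqref{sobolev} it satisfies \eqref{h-est}.

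\subsubsection*{The gauge condition}
On $\mathcal R$, equation \eqref{reduced} reads $\Ric[\g]_{\alpha\beta}=\nabla_{(\alpha}\Upsilon_{\beta)}$. The contracted Bianchi identity gives
\[
\nabla^\beta\nabla_\beta\Upsilon_\alpha+\Ric[\g]_\alpha{}^\beta\,\Upsilon_\beta=0 .
\]
The one-form $\Upsilon$ is supported in $\mathcal R$, so
\[
|v\sigma\Box\Upsilon|\leq C\big(|\Upsilon|+\sigma|\partial\Upsilon|\big)
\]
everywhere. Apply Lemma \ref{lemma:energy} to $\chi(v/T)\Upsilon$. The commutator terms are bounded by a multiple of $|\Upsilon|+\sigma|\partial\Upsilon|$ and are supported in $v\geq T$. Since $\|\Upsilon\|_{1,A}$ is finite, their norms tend to zero as $T\to\infty$. We obtain $\|\Upsilon\|_{1,A}\leq CA^{-1}\|\Upsilon\|_{1,A}$ for all large $A$, with $C$ independent of $A$. Hence $\Upsilon=0$, and $\g$ is Ricci-flat on $\mathcal R$. \qed

\end{document}
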